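\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Holomorphic sectional curvature in the canonical class]{Negative holomorphic sectional curvature does not pass to the canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By the Wu--Yau theorem, a compact K\"ahler manifold of negative holomorphic sectional curvature $H$ has a K\"ahler--Einstein metric. We show that this metric need not inherit the sign of $H$. In fact, in every dimension $n\geq 2$ there are simply connected projective K\"ahler manifolds of negative {\it bisectional} curvature whose canonical class contains no K\"ahler metric with $H\leq 0$. We also show that when the canonical class does contain a metric with $H<0$, the maximum of $H$ for the K\"ahler--Einstein metric can be arbitrarily large.
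\end{abstract}

\maketitle

\section{Introduction}

In \cite{WY}, Wu and Yau proved that a projective manifold $M$ with a K\"ahler metric of negative holomorphic sectional curvature $H$ has ample canonical bundle. The projectivity assumption was removed in \cite{TY}. Such a manifold therefore carries a unique K\"ahler--Einstein metric $\omega_{KE}$ with $\Ric(\omega_{KE})=-\omega_{KE}$. It lies in the {\em canonical class} $2\pi c_1(K_M)$. The theorem leaves open whether $\omega_{KE}$ itself has $H<0$. Khan and Zheng \cite[Question 1]{KZ} ask when a K\"ahler--Einstein metric with $H<0$ exists, and the hypothesis of the Wu--Yau theorem is the obvious necessary condition.\par
We prove that this condition is not sufficient, even if it is strengthened to negative bisectional curvature, and even if the Einstein equation is weakened to membership in the canonical class. To state the results, we use the following invariant of a K\"ahler class (cf.\ \cite{Zh}).

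\begin{definition}
Let $\alpha$ be a K\"ahler class on a compact complex manifold $M$. Set
$$\mu(\alpha):=\inf_{\omega\in\alpha}\ \max H_\omega,$$
where $\omega$ runs over the K\"ahler metrics in $\alpha$ and the maximum is taken over all non-zero tangent vectors of $M$. If $K_M$ is ample, write $\mu(M):=\mu(2\pi c_1(K_M))$. Thus $\mu(M)>0$ implies that no K\"ahler metric in the canonical class has $H\leq 0$.
\end{definition}

Our manifolds belong to the following family of complete intersections.

\begin{example}\label{ex}
Let $n\geq 2$, and let $B$ be a projective manifold of dimension $2n$ with a K\"ahler metric of negative bisectional curvature. One may take a compact ball quotient. Alternatively, Mohsen \cite{Mo} proved that in every dimension there are smooth complete intersections in projective space which carry such a metric. Fix a very ample line bundle $L$ on $B$. For
$$w=(a_0,b_0,\ldots,a_n,b_n)\in W:=H^0(B,L)^{2n+2},$$
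put
$$M_w:=\{(x,[u:v])\in B\times\PP^1\ |\ ua_i(x)+vb_i(x)=0,\ i=0,\ldots,n\}.$$
Let $W'\subset W$ be the Zariski open set on which these $n+1$ equations are transversal. It is non-empty by Bertini's theorem. For $w\in W'$, the manifold $M_w$ has dimension $n$. By the Lefschetz theorem it is connected, with $\pi_1(M_w)=\pi_1(B)$. By adjunction,
\begin{equation}\label{adj}
K_{M_w}=\big((K_B\otimes L^{n+1})\boxtimes\OO(n-1)\big)|_{M_w}.
\end{equation}

Let $W''\subset W'$ be the Zariski open set on which, in addition, the sections $a_i,b_i$ have no common zero. It is non-empty because $2n+2>\dim B$. For $w\in W''$, the projection $M_w\to B$ is an embedding, since wherever $(a_i,b_i)\neq(0,0)$ we have $[u:v]=[b_i(x):-a_i(x)]$. By the Gauss equation, the metric induced from $B$ has negative bisectional curvature. In particular, $K_{M_w}$ is ample.\par

However, there is also a parameter $w_0\in W'$ such that $M_{w_0}$ contains a rational curve. Fix $p\in B$, and let $w_0$ be general among those $w$ for which all $a_i,b_i$ vanish at $p$. Then $M_{w_0}$ contains $\Gamma:=\{p\}\times\PP^1$, and Bertini's theorem gives transversality away from $\Gamma$. Transversality along $\Gamma$ means that the covectors $u\,da_i+v\,db_i\in T_p^*B$, $i=0,\ldots,n$, are linearly independent for every $[u:v]$. This is a Zariski open condition. Since $L$ is very ample, the differentials at $p$ can be prescribed freely. The condition holds for $da_i=\xi_i$ and $db_i=\xi_{i+1}$, where $\xi_0,\ldots,\xi_{n+1}$ are linearly independent; such covectors exist as $n+2\leq 2n$. Hence $w_0\in W'$. By \eqref{adj}, $K_{M_{w_0}}\cdot\Gamma=n-1>0$. \qed
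\end{example}

Our first main result says that the curve $\Gamma$ still obstructs the curvature of the nearby manifolds, although it does not deform to them.

\begin{theorem}\label{main}
In Example \ref{ex}, there are a constant $\kappa>0$ and a neighborhood $T$ of $w_0$ (in the classical topology) such that $\mu(M_w)\geq\kappa$ for all $w\in T\cap W''$. In particular, for every $n\geq 2$ there is a simply connected projective manifold of dimension $n$ which has a K\"ahler metric of negative bisectional curvature, but whose canonical class contains no K\"ahler metric of semi-negative holomorphic sectional curvature.
\end{theorem}

We deduce this from a general statement about smooth families. Recall that if $\pi:\MM\to T$ is a proper holomorphic submersion onto a ball, then the inclusion of each fiber $M_t$ in $\MM$ is a homotopy equivalence. We use this to identify the homology groups of the fibers.

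\begin{theorem}\label{spec}
Let $\pi:\MM\to T$ be a proper holomorphic submersion with $n$-dimensional fibers onto a ball $T\subset\CC^m$ centered at $0$, and let $\theta$ be a K\"ahler form on $\MM$. Let $f:\PP^1\to M_0$ be a non-constant holomorphic map, with homology class $\gamma$. Then for every $V>0$ there is a $\kappa>0$ with the following property. If $t_j\to 0$ and $\omega_j$ are K\"ahler metrics on $M_{t_j}$ with
$$H_{\omega_j}\leq\kappa,\qquad \int_{M_{t_j}}\omega_j\wedge\theta^{n-1}\leq V,$$
then $[\omega_j]\cdot\gamma\to 0$.
\end{theorem}

No lower bound on the curvature of $\omega_j$ is assumed. The theorem applies to all K\"ahler classes at once, and it shows that semi-negativity of $H$ can be confined to a very small part of the K\"ahler cone.

\begin{corollary}\label{thin}
Let $n\geq 3$ and $\delta>0$. There is a simply connected projective manifold $M$ of dimension $n$, with a basis $\ell,h$ of $H^2(M,\ZZ)$, such that $\ell$ contains a K\"ahler metric of negative bisectional curvature and all classes $a\ell+bh$ with $a,b>0$ are K\"ahler, while a class $a\ell+bh$ can contain a K\"ahler metric with $H\leq 0$ only if $|b|\leq\delta a$.
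\end{corollary}

When $K_M$ is ample, the normalized K\"ahler--Ricci flow converges smoothly to $\omega_{KE}$ from any initial K\"ahler metric \cite{Cao}, \cite{TZ}. Theorem \ref{main} thus has the following immediate consequence.

\begin{corollary}\label{flow}
On the manifolds of Theorem \ref{main}, every solution of the K\"ahler--Ricci flow has $\max H>0$ at all sufficiently large times. In particular, in every dimension $n\geq2$, the flow on compact manifolds preserves neither negative holomorphic sectional curvature nor negative bisectional curvature.
\end{corollary}

One might still hope that $\omega_{KE}$ has $H\leq0$ once the cohomological obstruction is removed. Our second main result shows that in this situation there is no upper bound at all.

\begin{theorem}\label{ke}
For every $\Lambda>0$ there is a projective surface whose canonical class contains a K\"ahler metric of negative bisectional curvature, and whose K\"ahler--Einstein metric satisfies $\max H>\Lambda$. In every dimension $n\geq3$, the same holds with holomorphic sectional curvature in place of bisectional curvature.
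\end{theorem}

We now compare these statements with earlier work. The closest result known to us is due to Broder and Gaussier \cite{BG}. They construct projective surfaces with $2/7<c_1^2/c_2<1/3$ which have a Hermitian metric with $H<0$, but whose K\"ahler--Einstein metric cannot have $H<0$. In Theorem \ref{main}, the given metric is K\"ahler with negative bisectional curvature, and the whole canonical class is excluded. Our surfaces have ample cotangent bundle, so they satisfy $c_1^2>c_2$ and lie outside that range of slopes. For the opposite sign, a computer-assisted proof in \cite{BHHPW} shows that $H$ is not everywhere positive for the K\"ahler--Einstein metric on the plane blown up in three points. On the side of existence, Guenancia and Hamenst\"adt \cite{GH} construct compact K\"ahler--Einstein manifolds of negative sectional curvature which are not ball quotients. Lastly, Theorem \ref{ke} rests on the concentration of curvature near a node. This phenomenon is familiar from gluing constructions such as \cite{BR}, but we give a direct argument which does not use them.\par

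Our examples in Theorem \ref{main} contain homologically non-trivial $2$-spheres, so they have no Riemannian metric of non-positive sectional curvature. They do not decide the following question.

\begin{question}
Let $M$ be a compact K\"ahler manifold of negative Riemannian sectional curvature. Does its K\"ahler--Einstein metric have $H<0$?
\end{question}

\section{Proofs of the theorems}

We write $\omega=\sqrt{-1}\sum g_{i\overline j}\,dz_i\wedge d\overline z_j$ and $|v|^2=\sum g_{i\overline j}v_i\overline v_j$. Our curvature conventions are
\begin{equation}\label{curv}
R_{i\overline jk\overline l}=-\partial_k\partial_{\overline l}\,g_{i\overline j}+\sum_{p,q} g^{p\overline q}\,\partial_kg_{i\overline q}\,\partial_{\overline l}\,g_{p\overline j},\qquad H(v)=\frac{R_{v\overline vv\overline v}}{|v|^4}.
\end{equation}
If $H\leq\kappa$ and $F$ is a holomorphic map from a disc, then by the Gauss equation the function $\lambda=|F'|^2$ satisfies
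\begin{equation}\label{gauss}
\partial_z\partial_{\overline z}\log\lambda\geq-\kappa\lambda\qquad\text{wherever }\lambda>0.
\end{equation}
We denote by $D(x,r)$ the Euclidean ball in $\CC^n$, and put $D_r=D(0,r)$.\par\medskip

\noindent {\bf Proof of Theorem \ref{spec}.} We first bound the metrics from above. Since $\pi$ is a proper submersion, there are finitely many holomorphic charts $(z,t)\in D_3\times T'$ of $\MM$, where $T'\subset T$ is a smaller ball about $0$, such that $\pi(z,t)=t$ and the sets $D_{1/2}\times T'$ cover all fibers near $M_0$. For small $t$, the form $\theta$ is uniformly equivalent to the Euclidean form on $D_2\times\{t\}$. The integral of the Euclidean trace of $\omega_j$ over $D_2\times\{t_j\}$ is therefore at most a fixed multiple of $V$. By Lemma \ref{bound} below, there are $\kappa_0,C>0$, depending only on $(\MM,\pi,\theta)$ and $V$, such that if $\kappa\leq\kappa_0$, then
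\begin{equation}\label{upper}
\omega_j\leq C\,\theta|_{M_{t_j}}\qquad\text{for all large }j.
\end{equation}
Choose $c>0$ with $f^*\theta\leq c\,(1+|z|^2)^{-2}\sqrt{-1}\,dz\wedge d\overline z$ on $\PP^1$. We will show that
$$\kappa:=\min(\kappa_0,1/A),\qquad\text{where } A:=2cC,$$
has the required property.\par

Next, we move large discs of $f$ into the nearby fibers. The graph of $f|_\CC$ is a closed Stein submanifold of $\CC\times\MM$, so by Siu's theorem \cite{Siu} it has a Stein neighborhood $U$. By Cartan's Theorem B, the coordinate vector fields of $T$ lift to holomorphic vector fields on $U$ with zero $\CC$-component. Fix $\rho>1$. Applying the flows of these fields successively to the part of the graph over $\{|z|\leq2\rho\}$, we obtain, for small $t$, holomorphic maps
$$F_t:\{|z|<2\rho\}\to M_t$$
which depend holomorphically on $t$ and satisfy $F_0=f$.\par

Let $\lambda_j=|F_{t_j}'|^2$, measured with $\omega_j$. By \eqref{upper} and the choice of $c$, for all large $j$ we have
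\begin{equation}\label{lam}
\lambda_j(z)\leq\frac{A}{(1+|z|^2)^2}\qquad\text{for }|z|\leq\rho.
\end{equation}
Since $\kappa A\leq1$, it follows from \eqref{gauss} and \eqref{lam} that
$$\partial_z\partial_{\overline z}\log\big((1+|z|^2)\lambda_j\big)\geq\frac{1-\kappa A}{(1+|z|^2)^2}\geq0$$
at the points of this disc where $\lambda_j>0$. We apply the maximum principle and use \eqref{lam} on the circle $|z|=\rho$. This gives $(1+|z|^2)\lambda_j\leq A/(1+\rho^2)$ on the whole disc. In particular,
\begin{equation}\label{hemi}
0\leq\int_{|z|\leq1}F_{t_j}^*\omega_j\leq\frac{2\pi A}{\rho^2}.
\end{equation}
The map $z\mapsto f(1/z)$ satisfies the same bound as $f$, with the same $c$. So it has deformations $G_t:\{|z|<2\rho\}\to M_t$ for which \eqref{hemi} holds as well.\par

Finally, we assemble a sphere from the two unit discs. The loops $F_{t_j}(\zeta)$ and $G_{t_j}(1/\zeta)$, $|\zeta|=1$, both converge to $f(\zeta)$ in $C^1$. For large $j$, join their corresponding points by the shortest geodesics of $\theta|_{M_{t_j}}$. The lengths of these segments tend to zero, and their derivatives with respect to $\zeta$ stay bounded. They thus form an annulus in $M_{t_j}$ whose $\theta$-area tends to zero. By \eqref{upper} and Wirtinger's inequality, the integral of $\omega_j$ over this annulus also tends to zero.\par

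The two discs and the annulus define a piecewise smooth map $S^2\to M_{t_j}$. As $j\to\infty$, these maps converge uniformly to the composition of $f$ with the degree one map which collapses the annulus onto the equator. For large $j$ they are therefore homotopic to $f$ in $\MM$, and they represent $\gamma$. Hence
$$\limsup_{j\to\infty}\big|[\omega_j]\cdot\gamma\big|\leq\frac{4\pi A}{\rho^2}.$$
Neither $A$ nor $\kappa$ depends on $\rho$, and we conclude by letting $\rho\to\infty$. \qed\par\medskip

The following lemma combines Berger's averaging argument with the Heinz--Schoen method for small energy estimates (see \cite{Sch}). Let $\beta$ denote the volume of $D_1$.

\begin{lemma}\label{bound}
Let $\omega$ be a K\"ahler metric on $D_2\subset\CC^n$ with $H\leq\kappa$, where $\kappa>0$. Put $\tau=\sum_i g_{i\overline i}$, and assume that $\int_{D_2}\tau\leq E$ with respect to Lebesgue measure. If $\kappa E\leq\beta/(64(n+1))$, then $\tau\leq32E/\beta$ on $D_{1/2}$.
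\end{lemma}

\begin{proof}
Let $v$ be a constant vector of Euclidean length one. The last term of $R_{v\overline vv\overline v}$ in \eqref{curv} is non-negative, and $|v|^2\leq\tau$, so
$$\sum_{i,j,k,l}\partial_k\partial_{\overline l}\,g_{i\overline j}\;v_i\overline v_jv_k\overline v_l\geq-\kappa\tau^2.$$
The mean of $v_i\overline v_jv_k\overline v_l$ over the unit sphere is $(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})/(n(n+1))$. The K\"ahler condition gives $\partial_{\overline i}\,g_{i\overline k}=\partial_{\overline k}\,g_{i\overline i}$. Averaging over $v$, we therefore obtain, for $\Delta=4\sum_k\partial_k\partial_{\overline k}$,
\begin{equation}\label{lap}
\Delta\tau\geq-2n(n+1)\kappa\tau^2.
\end{equation}
Since $\omega$ is closed and positive, Lelong's monotonicity theorem \cite[Chapter III, \S5]{Dem} says that $r^{2-2n}\int_{D(x,r)}\tau$ is non-decreasing in $r$. So for $|x|\leq1$ and $r\leq1$, the mean of $\tau$ over $D(x,r)$ is at most $E/(\beta r^2)$.\par

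Let $Q$ be the maximum of $(1-|x|)^2\tau(x)$ on $\overline{D_1}$, attained at $x_0$. Write $d=1-|x_0|>0$ and $\tau_0=\tau(x_0)$. On $D(x_0,d/2)$ we have $\tau\leq4\tau_0$. By \eqref{lap}, the function $\tau+8(n+1)\kappa\tau_0^2|x-x_0|^2$ is subharmonic there. Thus
$$\tau_0\leq\frac{E}{\beta r^2}+8(n+1)\kappa\tau_0^2r^2\qquad\text{for }0<r\leq d/2.$$
In terms of $s=\tau_0r^2$, this reads
$$1\leq\frac{E}{\beta s}+8(n+1)\kappa s\qquad\text{for }0<s\leq Q/4.$$
At $s=2E/\beta$, the right-hand side is at most $3/4$. Hence $Q<8E/\beta$, and on $D_{1/2}$ we get $\tau\leq4Q\leq32E/\beta$.
\end{proof}

\noindent {\bf Proof of Theorem \ref{main}.} Over a ball $T\subset W'$ centered at $w_0$, the manifolds $M_w$ form a smooth family $\MM\subset B\times\PP^1\times T$. Let $\theta$ be the restriction of a product K\"ahler form, and let $\gamma$ be the class of $\Gamma$. By \eqref{adj}, the number
$$V:=\int_{M_w}2\pi c_1(K_{M_w})\wedge\theta^{n-1}$$
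does not depend on $w$. It is positive, since $K_{M_w}$ is ample for $w\in W''$. Let $\kappa$ be the constant given by Theorem \ref{spec}. Suppose that $w_j\to w_0$, with $w_j\in W''$ and $\mu(M_{w_j})<\kappa$. Then there are K\"ahler metrics $\omega_j$ in the canonical classes with $H\leq\kappa$, and Theorem \ref{spec} yields $[\omega_j]\cdot\gamma\to0$. But \eqref{adj} gives $[\omega_j]\cdot\gamma=2\pi(n-1)$ for all $j$. This contradiction proves the first assertion, after shrinking $T$.\par

The set $T\cap W''$ is non-empty because $W''$ is dense in $W$. If $B$ is one of Mohsen's complete intersections, then $B$ and $M_w$ are simply connected. This proves the second assertion. \qed\par\medskip

\noindent {\bf Proof of Corollary \ref{thin}.} Take for $B$ one of Mohsen's complete intersections, and let $\ell$ and $h$ be the pull-backs to $M_w$ of the hyperplane classes of $B$ and $\PP^1$. As $n\geq3$, they form a basis of $H^2(M_w,\ZZ)$ by the Lefschetz theorem. The classes $a\ell+bh$ with $a,b>0$ are restrictions of K\"ahler classes. Since $b_2(B)=1$, for $w\in W''$ the class $\ell$ contains a multiple of the metric induced from $B$.\par

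Suppose that the last assertion fails for all $w\in W''$. Then there are $w_j\to w_0$ and K\"ahler metrics $\omega_j$ on $M_{w_j}$ with $H\leq0$, whose classes $a_j\ell+b_jh$ satisfy $|b_j|>\delta a_j$. We rescale so that $a_j^2+b_j^2=1$. The integrals $\int\omega_j\wedge\theta^{n-1}$ are then bounded, and Theorem \ref{spec} gives $b_j=[\omega_j]\cdot\gamma\to0$. It follows that $a_j\to-1$. But $\int\ell\wedge\theta^{n-1}$ is a positive constant, so $\int\omega_j\wedge\theta^{n-1}<0$ for large $j$, which is absurd. \qed\par\medskip

For the last theorem, the obstruction has to come from the Einstein equation. We use the uniqueness of $\omega_{KE}$ to find a totally geodesic $2$-sphere, and the Schwarz lemma for volume forms to show that it has small area.\par\medskip

\noindent {\bf Proof of Theorem \ref{ke}.} Let $B$ be a compact three-dimensional ball quotient with an anti-holomorphic involution $\sigma$ which fixes a point $p$. For instance, the matrices over $\ZZ[\sqrt2,\sqrt{-1}]$ which preserve the form $|z_1|^2+|z_2|^2+|z_3|^2-\sqrt2\,|z_0|^2$ constitute a cocompact lattice (cf.\ \cite{Bo}). A principal congruence subgroup of suitable level in $\ZZ$ acts freely on the ball, and complex conjugation descends to the quotient. Let $\omega_B$ be the complex hyperbolic metric with $\Ric(\omega_B)=-\omega_B$.\par

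Call a section of $K_B^m$ {\em real} if it is fixed by the anti-linear involution induced by $\sigma$. Near $p$, use coordinates in which $\sigma$ is complex conjugation, and the associated frame of $K_B^m$. Let $\mathfrak m_p$ be the ideal sheaf of $p$, and take $m$ so large that $K_B^m$ and $K_B^m\otimes\mathfrak m_p^2$ are globally generated. The real sections of $K_B^m\otimes\mathfrak m_p^2$ with positive definite quadratic part at $p$ form a non-empty open subset of a real form of $H^0(B,K_B^m\otimes\mathfrak m_p^2)$. This subset is Zariski dense. By Bertini's theorem, it contains a section $s_0$ which is transversal to zero away from $p$. Choose also a real section $s_1$ with $s_1(p)=1$. By the real-analytic Morse lemma and complexification, there are holomorphic coordinates $x_1,x_2,x_3$ centered at $p$ in which $\sigma$ is complex conjugation and
$$s_0/s_1=x_1^2+x_2^2+x_3^2.$$

For small $r>0$, the surface $M_r:=\{s_0=r^2s_1\}$ is smooth, connected and $\sigma$-invariant. By adjunction, $(m+1)\omega_B|_{M_r}$ lies in its canonical class. This metric has negative bisectional curvature. Let $\omega$ be the K\"ahler--Einstein metric of $M_r$. By uniqueness, $\sigma^*\omega=-\omega$, so $\sigma$ is an isometry. The sphere
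$$S:=\{x\in\RR^3\ |\ x_1^2+x_2^2+x_3^2=r^2\}$$
is a component of its fixed point set. Hence $S$ is totally geodesic and Lagrangian in $(M_r,\omega)$.\par

We claim that the area of $S$ is $O(r)$. In the coordinates $u=x_1+\sqrt{-1}x_2$, $v=x_1-\sqrt{-1}x_2$, $z=x_3$, the surface $M_r$ is given by $uv+z^2=r^2$. There is a fixed $\delta>0$ such that, for all small $r$, the formula
$$\Psi(u,s)=\big(u,\ -s(2r+us),\ r+us\big)$$
defines a holomorphic map from the bidisc $P=\{|u|<\delta,\ |s|<2\}$ to $M_r$. The hemisphere $S\cap\{z\geq0\}$ is the diffeomorphic image under $\Psi$ of the disc
$$\Sigma=\Big\{\Big(u,\ -\frac{\overline u}{r+z}\Big)\ \Big|\ |u|^2+z^2=r^2,\ z\geq0\Big\}.$$
For $r\leq\delta/2$, this disc lies in the fixed compact set $P_0=\{|u|\leq\delta/2,\ |s|\leq1\}$.\par

Let $\omega_P$ be the product of Poincar\'e metrics on $P$ with $\Ric(\omega_P)=-\omega_P$. The Schwarz lemma for volume forms \cite[Section 2.4]{Kob} states that $\Psi^*\omega^2\leq\omega_P^2$. So if $G$ denotes the Hermitian matrix of $\Psi^*\omega$ in the coordinates $(u,s)$, then $\det G\leq C_1^2$ on $P_0$, with $C_1$ independent of $r$. An orthogonal basis of a Lagrangian plane is also orthogonal for the Hermitian product. The area element of $\Sigma$ is therefore $2\sqrt{\det G}\,|du\wedge ds|$. From $z=r+us$ we get $du\wedge ds=u^{-1}du\wedge dz$. On $\Sigma$, where $|u|$ is a function of $z$, this equals $\sqrt{-1}\,d(\arg u)\wedge dz$. Hence $\int_\Sigma|du\wedge ds|=2\pi r$. The other hemisphere is treated by replacing $z$ with $-z$, and we obtain
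$$\operatorname{area}(S)\leq8\pi C_1r.$$
By the Gauss--Bonnet theorem, the Gaussian curvature of $S$ is at least $1/(2C_1r)$ at some point $q$. As $S$ is totally geodesic, this is a sectional curvature of $\omega$.\par

It remains to pass to $H$. Let $\eta$ be the maximum of $H$ at $q$. By Berger's formula and $\Ric(\omega)=-\omega$, the mean of $H$ over the unit sphere of $T_qM_r$ is $-2/3$. So the non-negative function $\eta-H$ has mean $\eta+2/3$. In a unitary frame, it belongs to a fixed finite-dimensional space of functions on the sphere, where the $L^1$-norm and the supremum norm are equivalent. Moreover, the curvature tensor of a K\"ahler metric is a fixed linear function of $H$. All sectional curvatures at $q$ are thus at most $C_2(\eta+1)$, for a universal constant $C_2$. We conclude that
$$\max H_\omega\geq\frac{1}{2C_1C_2\,r}-1,$$
which exceeds $\Lambda$ for small $r$.\par

For $n\geq3$, take $M_r\times N$, where $N$ is a compact ball quotient of dimension $n-2$. The product of $(m+1)\omega_B|_{M_r}$ with the K\"ahler--Einstein metric of $N$ lies in the canonical class and has $H<0$. The K\"ahler--Einstein metric of $M_r\times N$ is the product of those of the factors, so it has $\max H>\Lambda$. \qed

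\begin{remark}
The restriction on the size of $\kappa$ in Theorem \ref{spec} cannot be dropped: the metrics $\theta|_{M_t}$ have bounded curvature near $t=0$, and their degree on $\gamma$ is a positive constant. On the other hand, the negatively curved metrics which the manifolds of Example \ref{ex} inherit from $B$ have degree zero on $\gamma$. So one also cannot strengthen the conclusion to the absence of rational curves in $M_0$. These metrics escape the obstruction by collapsing $\Gamma$ in the limit, which metrics in the canonical class cannot do.
\end{remark}

\end{document}
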